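\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\bS}{\mathbf S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\out}{\mathrm{out}}
\newcommand{\slab}{\mathrm{sl}}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}
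\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Fully nonlinear dispersive systems]{Wellposedness of fully nonlinear dispersive systems\\ of arbitrary order for large nontrapping data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that fully nonlinear dispersive systems $\rd_t u=F(u,\nabla u,\dots,\nabla^m u)$, of any order $m\ge2$ and in any dimension, are locally wellposed for regular nontrapping data of any size. The principal symbol is assumed to be symmetrizable. It need not be elliptic, its eigenvalues may change multiplicity, and the nonlinear terms of lower order are unrestricted. This extends the large data theory of quasilinear Schr\"odinger equations, initiated by Kenig--Ponce--Vega and Kenig--Ponce--Rolvung--Vega, to all orders and to matrix principal symbols. As an application, we solve the Cauchy problem for higher order Schr\"odinger map flows, including the generalized bi-Schr\"odinger flow, in every dimension.

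The proof rests on an idea of Jeong and Oh: a renormalization symbol can be cut off in physical space, because only its size matters at high frequencies. We apply it to a symbol which is a function of the principal matrix, and so avoid diagonalizing the system.
\end{abstract}
\maketitle

\section{Introduction}

Fix integers $d,n\ge1$ and $m\ge2$. On $\R_t\times\R^d_x$, consider the evolution system
\begin{equation}\label{eq:main}\tag{NLD}
\rd_t u=F(j^mu),\qquad j^mu=(\rd_x^\alpha u)_{|\alpha|\le m},
\end{equation}
where $u$ takes values in $\R^n$, the function $F=F(U)$ is smooth on an open set $\cO\ni0$ of jets $U=(U_\alpha)_{|\alpha|\le m}$, and $F(0)=0$. For data and solutions it is always understood that $j^mu$ ranges in a compact subset of $\cO$. With $F_\alpha=\rd F/\rd U_\alpha$, the linearized operator, its symbol and its principal matrix are
\[
L_u=\sum_{|\alpha|\le m}F_\alpha(j^mu)\rd^\alpha,\qquad
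\ell(U,\xi)=\sum_{|\alpha|\le m}F_\alpha(U)(i\xi)^\alpha,\qquad
P(U,\xi)=i\sum_{|\alpha|=m}F_\alpha(U)(i\xi)^\alpha .
\]
The system is \emph{symmetrizable} if there is a smooth positive definite Hermitian matrix $\bS(U,\xi)$, homogeneous of degree $0$ in $\xi\neq0$, such that $\bS P$ is Hermitian. We then introduce the Hermitian symbols
\[
H_u(x,\xi)=(\bS^{1/2}P\bS^{-1/2})(j^mu(x),\xi),\qquad H_\infty(\xi)=(\bS^{1/2}P\bS^{-1/2})(0,\xi).
\]

For $m=1$, symmetry of the principal part is all that local wellposedness requires; see \cite{Ka}. For $m\ge2$ the terms of orders $1,\dots,m-1$ lose derivatives in the energy estimate, and the loss can be real \cite{Miz}. It has to be recovered from the fact that waves of high frequency leave bounded regions quickly. For Schr\"odinger equations with large data, this was achieved under a nontrapping assumption by Kenig--Ponce--Vega \cite{KPV98,KPV04} and Kenig--Ponce--Rolvung--Vega \cite{KPRV}, and at low regularity by Marzuola--Metcalfe--Tataru \cite{MMT} and Pineau--Taylor \cite{PT}. To our knowledge, it has remained open whether nontrapping suffices for equations of order $m\ge3$ in dimensions $d\ge2$, and for general systems of any order $m\geq 2$ whose eigenvalues cross. This paper answers both questions affirmatively, with the following notion of nontrapping.

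\begin{definition}[Rays]\label{def:ray}
Let $H(x,\xi)$ be Hermitian, of class $C^1$, and homogeneous of degree $m$ in $\xi\ne0$. Let $\Sigma$ be the set of $z=(x,\theta,\tau)\in\R^d\times\Sph\times\R$ such that $\tau$ is an eigenvalue of $H(x,\theta)$. To a corresponding unit eigenvector $v$ we attach
\[
X=\brk{\rd_\xi H\,v,v},\qquad \Xi=-\brk{\rd_xH\,v,v},\qquad
V(z,v)=\big(X,\ \Xi-(\Xi\cdot\theta)\theta,\ -m\tau\,\Xi\cdot\theta\big).
\]
A \emph{ray} is a locally Lipschitz curve in $\Sigma$ whose derivative lies, almost everywhere, in the convex hull of the vectors $V(z,v)$ at the current point $z$. We call $H$ \emph{nontrapping} if $x(t)$ is unbounded along every ray defined on $[0,\infty)$.
\end{definition}

Near an eigenvalue of constant multiplicity, $V$ is the Hamiltonian vector field of that eigenvalue, multiplied by $|\xi|^{1-m}$ and written in the variables $(x,\xi/|\xi|,\tau/|\xi|^m)$. For scalar symbols, rays are therefore the usual bicharacteristics.

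We measure the data in the norm
\[
\nrm{u}_{\cH^s}=\nrm{u}_{H^s}+\nrm{\brk x^\sigma u}_{L^2}.
\]
Throughout, $\sigma$ is a fixed number in $(\frac12,1]$. If the system is \emph{cubic}, meaning that $\rd_U^2F(0)=0$ and $\rd_U\bS(0,\xi)=0$, we also allow $\sigma=0$, so that $\cH^s=H^s$.

\begin{theorem}[Main theorem, simple version]\label{thm:system}
There is $s_0=s_0(m,d,\sigma)$ with the following property. Let \eqref{eq:main} be symmetrizable, let $s>s_0$ and $u_0\in\cH^s$, and assume:
\begin{enumerate}
\item {\bf Conservation at infinity.} The Hermitian part of $\bS(0,\xi)\ell(0,\xi)$ is bounded for $|\xi|\ge1$.
\item {\bf Dispersion at infinity.} $H_\infty$ is nontrapping.
\item {\bf Nontrapping.} $H_{u_0}$ is nontrapping.
\end{enumerate}
Then \eqref{eq:main} is locally wellposed in $\cH^s$ for data in a neighborhood of $u_0$.
\end{theorem}

Wellposedness includes uniqueness, continuous dependence and persistence of regularity; see Theorem~\ref{thm:precise}. Assumptions (1) and (2) concern only the linearization at $0$. The second says that $0$ is not an average of group velocities $X$ belonging to one eigenspace. By Euler's identity $\theta\cdot X=m\tau$, this is automatic for nonzero eigenvalues.

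One important class needs a separate statement. Consider the complex scalar equation
\begin{equation}\label{eq:scalar}
i\rd_tu=\sum_{|\alpha|=m}a_\alpha(j^{m-1}u)D^\alpha u+p_{\mathrm{low}}(D)u+G(j^{m-1}u),\qquad D=-i\nabla .
\end{equation}
Here the $a_\alpha$ are smooth and real, $p_{\mathrm{low}}$ is a real polynomial of degree less than $m$, and $G$ is smooth, not necessarily holomorphic, with $G(0)=0$ and $dG(0)=0$. This is a system with $n=2$ and $\bS=I$. Put $p_u=\sum a_\alpha(j^{m-1}u)\xi^\alpha$ and $p_\infty=\sum a_\alpha(0)\xi^\alpha$. For even $m$, the principal matrix of the system for $(u,\bar u)$ is $\diag(p_u,-p_u)$, which has stationary rays wherever $p_u=0$. The scalar nontrapping condition is nevertheless enough.

\begin{theorem}[Scalar equations]\label{thm:scalar}
Let $s>s_0$ and $u_0\in\cH^s$. If $\nabla p_\infty(\xi)\ne0$ for $\xi\ne0$ and $p_{u_0}$ is nontrapping, then \eqref{eq:scalar} is locally wellposed in $\cH^s$ for data in a neighborhood of $u_0$.
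\end{theorem}

The nontrapping of the datum is often automatic.

\begin{corollary}\label{cor:auto}
Assumption (3) of Theorem~\ref{thm:system} may be omitted in each of the following cases:
\begin{enumerate}
\item[(a)] $u_0$ is small in $\cH^{s_0}$;
\item[(b)] the system is semilinear, that is, $P$ and $\bS$ do not depend on $U$;
\item[(c)] $d=1$ and $P(U,1)$ is invertible for all $U$;
\item[(d)] $\omega\cdot\rd_\xi H_{u_0}$ is everywhere positive definite for some fixed $\omega\in\R^d$.
\end{enumerate}
\end{corollary}

For instance, (d) applies to all data for the quasilinear Zakharov--Kuznetsov equation $\rd_tu+a(j^2u)\rd_1\Delta u=G(j^2u)$, with $a>0$ and $G$ at least quadratic.

For a geometric application, let $(\mathcal N,J,g)$ be a closed almost Hermitian manifold and $y_0\in\mathcal N$. For a map $u:\R^d\to\mathcal N$, let $\Delta_u=\sum_j\nabla_j\nabla_j$ be the covariant Laplacian along $u$. Given $l\ge1$, consider
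\begin{equation}\label{eq:map}
\rd_tu=J\Delta_u^{l-1}\sum_j\nabla_j\rd_ju+G(j^{2l-1}u),
\end{equation}
where $G$ is smooth with values in $T_u\mathcal N$.

\begin{corollary}[Higher order Schr\"odinger maps]\label{cor:map}
Suppose that the constant map $y_0$ solves \eqref{eq:map}, and that the linearization of the right-hand side at $y_0$ is skew-adjoint. Then, for every $d$ and every $s>s_0(2l,d,\sigma)$ with $\frac12<\sigma\le1$, the flow \eqref{eq:map} is locally wellposed for all maps with $u_0-y_0\in\cH^s$ in a Euclidean embedding of $\mathcal N$.
\end{corollary}

\begin{remark}[Why convex hulls]\label{rem:example}
It would not be enough to assume that each smooth eigenvalue branch is nontrapping. On $\R^2_{x,y}$, take $\chi,\chi_0\in C_c^\infty(\R)$ with $\chi_0\ne0$ and $\chi=1$ on $\supp\chi_0$, and let
\[
L=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\rd_y\Delta-\chi(x)\sech y\begin{pmatrix}0&1\\1&0\end{pmatrix}\rd_x^2,\qquad
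v_\lambda=e^{i\lambda x}\chi_0(x)\sech y\begin{pmatrix}e^{y/2}\\ e^{-y/2}\end{pmatrix}.
\]
Both branches are nontrapping. However, direct substitution gives $Lv_\lambda=\frac12\lambda^2v_\lambda+O_{L^2}(\lambda)$. Testing with $e^{\lambda^2t/2}v_\lambda$ on $[0,K\lambda^{-2}]$, and letting first $\lambda$ and then $K$ tend to infinity, we see that $\rd_t-L$ obeys no $L^2$ estimate. At the frequency direction $(1,0)$ the branches cross with opposite velocities, so Definition~\ref{def:ray} detects a stationary ray.
\end{remark}

\begin{remark}[Limitations]
We do not compute $s_0$. For $m=2$, Theorem~\ref{thm:scalar} requires much more regularity than \cite{MMT,PT}. We also do not claim that every trapped ray causes illposedness.
\end{remark}

\subsection{Main ideas}

\subsubsection{Basic setup}
After differentiation and symmetrization, one has to estimate solutions of
\[
\rd_tv=\Op(-iH+b)v+\cdots,
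\]
where $b$ has order $m-1$ and is large, but decays in $x$. We look for a positive operator $\cW$ of order $0$ such that $\brk{\cW v,v}$ grows at a bounded rate.

\subsubsection{Previous approaches}
For scalar $H$, Doi \cite{Doi} takes the symbol of $\cW$ to be strongly monotone along bicharacteristics. Chihara \cite{Ch02} carried this out for linear scalar equations of higher order. For nonelliptic Schr\"odinger equations, the coupling with $\bar v$ leads instead to a transport equation for the symbol, whose solution is not a classical symbol \cite{KPV98,KPRV}.

In their work on electron magnetohydrodynamics, Jeong and Oh \cite{JO} cut this solution off at a large distance $R$, and compensate for the cutoff by a function which is monotone across a slab. The new errors involve only the tails of the coefficients, but they are multiplied by an operator which depends on $R$. Their \emph{high frequency Calder\'on--Vaillancourt trick} removes the apparent circularity. At high frequencies, the norm of that operator is governed by the size of its symbol, and the size is bounded independently of $R$. Pineau and Taylor \cite{PT} adapted this strategy to ultrahyperbolic Schr\"odinger equations.

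\subsubsection{New ideas in this work}
We keep the localization scheme of \cite{JO} and add three ingredients.

First, the principal symbol $W$ of $\cW$ has to commute with $H$, yet it must distinguish between modes, whose eigenprojections may be discontinuous. We take
\[
W=w(x,\xi,H(x,\xi))
\]
with a smooth scalar function $w(x,\xi,\tau)$. This matrix is smooth across all crossings. On an eigenvector, its contribution to the energy identity is exactly the derivative $Vw$ (Lemma~\ref{lem:algebra}). The interaction between different eigenspaces is then removed by a correction of order $-1$.

Second, rays are not unique, so $w$ cannot be found by integrating along a flow. We maximize over approximate rays and mollify (Proposition~\ref{prop:escape}). This gives a function on $\{|x|\le2R\}$ whose size is bounded independently of $R$, with no useful bound on its derivatives. That is precisely the information which the scheme of \cite{JO} needs.

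Third, for $m\ge3$ the remainders in the symbolic calculus have positive order, and can be absorbed only if they decay in $x$. Localization is useful here for a new reason: it leaves us free to prescribe $\cW$ near infinity. There we place one monotone slab function for each of finitely many directions between Fourier multipliers which commute exactly with the limiting operator (Lemma~\ref{lem:exterior}). This replaces the single preferred direction available in \cite{JO}.

\subsection{Discussions}
\noindent{\bf Equations of higher order.} In one dimension, semilinear equations and systems of odd order were treated in \cite{KPV94,KS,HG}, and quasilinear or fully nonlinear equations of KdV type in \cite{CKS,Ak,AAW}. Levandosky \cite{Le} studied a class of third order equations in the plane under structural assumptions. In these settings the rays are monotone in one coordinate, and trapping does not arise.

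\medskip\noindent{\bf Crossing eigenvalues.} Positivity of a bracket on the kernel of $H-\tau$, and the associated generalized bicharacteristics, come from the linear theory of microhyperbolic systems; see Ivrii \cite{Iv}. For escape functions for matrix Schr\"odinger operators, see Jecko \cite{Je}. Our construction of an escape function follows the method used for Lyapunov functions of differential inclusions, as in \cite{CLS}.

\medskip\noindent{\bf Geometric flows.} Schr\"odinger maps into almost Hermitian manifolds were studied by Chihara \cite{Ch13}. For $l=2$, equation \eqref{eq:map} includes the generalized bi-Schr\"odinger flow of Ding and Wang \cite{DW} into closed K\"ahler manifolds. The existence results known to us for this flow and its relatives concern one-dimensional domains; see \cite{CO,On}.

\subsection{Structure of the paper}
{\bf Section~\ref{sec:prelim}} introduces the weights and the high frequency lemma. {\bf Section~\ref{sec:reform}} differentiates and symmetrizes the equation, and {\bf Section~\ref{sec:rays}} is devoted to rays. In {\bf Section~\ref{sec:lwp}} we state the precise theorem and deduce it from a linear estimate, which is proved in {\bf Section~\ref{sec:linear}}.

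\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
\begin{itemize}
\item $\Lambda=(1-\Delta)^{1/2}$, $\nrm{\cdot}$ is the $L^2$ norm, and $\Re A=\frac12(A+A^*)$. Linear operators act on $\C^n$-valued functions.
\item $\chi_R(x)=\chi_1(x/R)$, where $\chi_1$ is smooth, $0\le\chi_1\le1$, $\chi_1=1$ for $|x|\le1$ and $\chi_1=0$ for $|x|\ge2$.
\item A function $w(x,\theta,\tau)$ is identified with $w(x,\xi/|\xi|,\tau/|\xi|^m)$. Thus $Vw=(X\cdot\rd_x+\Xi\cdot\rd_\xi)w$ at $|\xi|=1$. Symbols which are singular at $\xi=0$ are cut off inside $\{|\xi|\le1\}$ before quantization.
\item \emph{Case I} is the setting of Theorem~\ref{thm:system}. \emph{Case II} is that of Theorem~\ref{thm:scalar} with $m$ even. For odd $m$, equation \eqref{eq:scalar} has $H_u=p_uI$ and belongs to Case I.
\end{itemize}

\subsection{Function spaces}
A \emph{weight} is a bounded smooth function $\rho>0$ on $\R^d$ such that
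\[
|\rd^\alpha\rho|\le C_\alpha\rho,\qquad \rho(x)\le C\brk{x-y}^2\rho(y).
\]
Decay is measured by summing over slabs. For $\omega\in\Sph$ and $j\in\mathbb Z$, set
\[
f_{\omega,j}=\sup_{|x\cdot\omega-j|\le1}|f(x)|,\qquad
\nrm f_{\slab}=\sup_\omega\sum_jf_{\omega,j},\qquad
f^{[\omega]}(r)=2\sum_j\brk{r-j}^{-2}f_{\omega,j}.
\]
Then
\begin{equation}\label{eq:slab}
|f(x)|\le f^{[\omega]}(x\cdot\omega)\le2\nrm f_\slab,\qquad \int_\R f^{[\omega]}\,dr\le2\pi\nrm f_\slab .
\end{equation}
Let $f^\sharp$ be the mollification at unit scale of $x\mapsto\sup_y\brk{x-y}^{-2}|f(y)|$, multiplied by a universal constant so that $f^\sharp\ge|f|$. We have $\nrm{f^\sharp}_\slab\lesssim\nrm f_\slab$. If $0<\nrm f_\slab<\infty$, then $f^\sharp$ and $f^{[\omega]}(x\cdot\omega)$ are weights with universal constants.

We say that $f$ has \emph{small tails} if $\nrm{\one_{|x|\ge R}f}_\slab\to0$ as $R\to\infty$. This property passes to $f^\sharp$, because the operation $\sharp$ is subadditive and sends bounded functions of compact support to $O(\brk x^{-2})$.

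If $\sigma>\frac12$, fix $\sigma'\in(\frac12,\sigma)$ and put $\iota=1$. If $\sigma=0$, put $\sigma'=0$ and $\iota=2$. For a large integer $k_0=k_0(m,d)\ge2m$, define
\[
\nrm u_Z=\nrm{\brk x^{\sigma'}u}_{H^{k_0+d}}.
\]
Sobolev's inequality on each slab, and Cauchy--Schwarz in $j$ when $\iota=1$, give
\begin{equation}\label{eq:Z}
\big\Vert\,|j^{k_0}u|^\iota\big\Vert_\slab^{1/\iota}\lesssim\nrm u_Z .
\end{equation}
The left side is a norm. Applying \eqref{eq:Z} to $(1-\chi_R)u$ shows that $|j^{k_0}u|^\iota$ has small tails.

\subsection{Pseudodifferential operators}
For a weight $\rho$, or a real power of one, $S^r_\rho$ denotes the class of matrix symbols with $|\rd_x^\alpha\rd_\xi^\beta a|\le C_{\alpha\beta}\,\rho(x)\brk\xi^{r-|\beta|}$. We write $S^r=S_1^r$. We use the Weyl quantization $\Op$, its composition law $\#$, and the bracket $\{a,b\}=\sum_j(\rd_{\xi_j}a\,\rd_{x_j}b-\rd_{x_j}a\,\rd_{\xi_j}b)$.

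\begin{proposition}[{\cite[Thms.~18.5.4 and 18.6.3]{Ho}}]\label{prop:calculus}
Operators in $\Op S^0$ are bounded on $L^2$. If $a\in S^r_\rho$ and $b\in S^{r'}_{\rho'}$, then
\[
a\#b\sim ab+\tfrac1{2i}\{a,b\}+\cdots .
\]
The term of index $j$ is a linear combination of the products $\rd_\xi^\alpha\rd_x^\beta a\,\rd_x^\alpha\rd_\xi^\beta b$ with $|\alpha|+|\beta|=j$. The remainder after the terms of index less than $j$ belongs to $S^{r+r'-j}_{\rho\rho'}$.
\end{proposition}

Each such bound involves finitely many seminorms and the constants of the weights. We use the calculus a bounded number of times, with orders bounded in terms of $m$. The integer $k_0(m,d)$ is fixed so that $j^{k_0}u$ controls all the seminorms which are needed.

We also use that $A\mapsto w(A)$ is smooth on Hermitian matrices when $w\in C^\infty(\R)$, and smooth in any parameters on which $w$ depends smoothly. To see this, cut off $w$ and write $w(A)$ as a superposition of the matrices $e^{itA}$.

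\subsection{Positivity and the high frequency trick}
The next lemma is a weighted, one-sided form of the high frequency Calder\'on--Vaillancourt trick of \cite[\S2.4]{JO}. The leading constant depends only on the values of the symbol, while its derivatives affect only the error. The proof is the classical square root argument for G{\aa}rding's inequality.

\begin{lemma}\label{lem:hf}
Let $\rho$ be a weight, $0\le r\le m$ and $\kappa\in\R$. Let $a\in S^{2r}_\rho$ satisfy $\Re a\ge\kappa\rho\brk\xi^{2r}$ for $|\xi|\ge\lambda_0$. Then for every $\eta>0$,
\[
\Re\brk{\Op(a)v,v}\ge(\kappa-\eta)\nrm{\rho^{1/2}\Lambda^rv}^2-C\nrm v_{H^{-m}}^2,
\]
where $C$ depends on $\kappa,\eta,\lambda_0$, on $\sup\rho$ and the constants of $\rho$, and on finitely many seminorms of $a$.
\end{lemma}

\begin{proof}
We may assume that $a$ is Hermitian. Put $f=\rho^{1/2}\Lambda^rv$. Let $e\in S^0$ be Hermitian and equal to $(\rho^{-1}\brk\xi^{-2r}a-\kappa+\frac\eta2)^{1/2}$ for $|\xi|\ge\lambda_0+1$. By Proposition~\ref{prop:calculus},
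\[
\rho^{-1/2}\Lambda^{-r}\Op(a)\Lambda^{-r}\rho^{-1/2}=\kappa-\tfrac\eta2+\Op(e)^2 \mod \Op S^{-1}.
\]
The quadratic form of the remainder is bounded by $C\nrm f^2_{H^{-1/2}}\le\frac\eta2\nrm f^2+C\nrm f^2_{H^{-r-m}}$. Finally, $\nrm f_{H^{-r-m}}\lesssim\nrm v_{H^{-m}}$, since $\rho^{1/2}\in S^0$.
\end{proof}

From now on we abbreviate $\nrm v_\rho=\nrm{\rho^{1/2}\Lambda^{(m-1)/2}v}$.

\section{Reformulation of \eqref{eq:main}}\label{sec:reform}

\subsection{The differentiated equation}
For an even integer $s\ge0$, expand $\Lambda^sL_u=\sum_{|\beta|\le s+m}c_\beta\rd^\beta$ by the Leibniz rule, and define
\[
L_u^{(s)}=\sum_{|\beta|>s}c_\beta\rd^\beta\Lambda^{-s}.
\]
The coefficients retained here are smooth functions of $j^{2m-1}u$, whatever the value of $s$. The operators $L_u^{(0)}$ and $L_u$ differ by a bounded multiplication operator.

\begin{lemma}\label{lem:tame}
For even $s\ge2m$ and $u\in H^\infty$,
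\[
\nrm{\Lambda^sF(j^mu)-L_u^{(s)}\Lambda^su}\le C\nrm u_{H^s},
\]
where $C$ depends on $s$, on $\nrm u_{W^{2m,\infty}}$, and on a compact subset of $\cO$ containing the range of $j^mu$.
\end{lemma}

\begin{proof}
Apart from $F(j^mu)$ itself, which is $O(|j^mu|)$, the function $\Lambda^sF(j^mu)$ is a sum of terms $f(j^mu)\rd^{\beta_1}u\cdots\rd^{\beta_r}u$ with $r\ge1$ and $\sum(|\beta_i|-m)_+\le s$. If one factor has order greater than $s$, the others have order less than $2m$. So the expression is affine in the derivatives $\rd^\beta u$ with $|\beta|>s$. Its linearization is $\Lambda^sL_u$, and hence the coefficient of such a derivative is $c_\beta$.

In the remaining terms, all $|\beta_i|\le s$. The bound is immediate if at most one factor has order greater than $2m$. If at least two do, then $\sum(|\beta_i|-2m)_+\le s-2m$, and we apply the Gagliardo--Nirenberg--Moser product inequality to $j^{2m}u\in L^\infty\cap H^{s-2m}$.
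\end{proof}

\subsection{Symmetrization}
Let $h_\infty(\xi)$ be the Hermitian part of $i(\bS^{1/2}\ell\,\bS^{-1/2})(0,\xi)$. Its principal part is $H_\infty$. The discarded part is a bounded finite sum of homogeneous terms, by assumption (1), and so belongs to $S^0$.

\begin{proposition}\label{prop:symm}
Let $s\ge0$ be even, $u\in C_c^\infty$, and let $\rho$ be a weight with $|j^{k_0}u|^\iota\lesssim\rho\lesssim1$. Put $E=\Op(\bS(j^mu,\xi)^{1/2})$. Then $EL_u^{(s)}=\tilde LE$ modulo $\Op S^0$, where
\begin{equation}\label{eq:tildeL}
\tilde L=\Op(-ih+b)\mod\Op S^{m-2}_\rho,\qquad h=h_\infty+H_u-H_\infty .
\end{equation}
Here $h-h_\infty\in S^m_\rho$ and $b=B(j^{m+1}u,\xi)\in S^{m-1}_\rho$. The function $B$ depends only on $F,\bS,s$; it is smooth, homogeneous of degree $m-1$ in $\xi$, and of size $O(|j^{m+1}u|^\iota)$ for $|\xi|=1$.

In Case II, in the variables $(v,\bar v)$, the symbol $h$ is diagonal and
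\begin{equation}\label{eq:caseII}
H_u=\begin{pmatrix}p_u&0\\0&-p_u\end{pmatrix},\qquad
b=\begin{pmatrix}\beta_1&\beta_2\\-\overline{\beta_2}&-\overline{\beta_1}\end{pmatrix}.
\end{equation}
\end{proposition}

\begin{proof}
The symbols of $L^{(s)}_u$, $E$ and $E_1=\Op(\bS^{-1/2})$ differ from their values at $u=0$ by elements of $S^m_\rho$, $S^0_\rho$ and $S^0_\rho$, respectively. These differences have expansions into homogeneous terms within the weighted classes, and Proposition~\ref{prop:calculus} shows that this structure is stable under composition.

Write $E_1E=1-T$ with $T\in\Op S^{-1}$, and set $E'=(1+T+\dots+T^{m-1})E_1$. Then $E'E=1$ modulo $\Op S^{-m}$, so $EL^{(s)}_u=(EL_u^{(s)}E')E$ modulo $\Op S^0$. At $u=0$, the symbol of $EL^{(s)}_uE'$ is $-ih_\infty$ modulo $S^0$. The difference from this value has leading term $-i(H_u-H_\infty)$. We call its next term $b$; it involves at most one derivative of functions of $j^mu$. This proves \eqref{eq:tildeL}.

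In Case II we have $\bS=I$. An operator $v\mapsto\Op(a_1)v+\Op(a_2)\bar v$ gives a system whose second row is $(\overline{a_2(x,-\xi)},\overline{a_1(x,-\xi)})$. Since $s$ and $m$ are even, the terms of degree $m$ in $a_1,a_2$ are even in $\xi$, and those of degree $m-1$ are odd. This gives \eqref{eq:caseII}. The linear part of \eqref{eq:scalar} does not contain $\bar u$, so $h_\infty$ is diagonal.
\end{proof}

\section{Analysis of rays}\label{sec:rays}

Fix $u_0\in Z$ satisfying the nontrapping assumptions, and write
\[
H_0=H_{u_0},\qquad \rho_0=\big(|j^{k_0}u_0|^\iota+\brk x^{-2}\big)^\sharp .
\]
The weight $\rho_0$ has small tails. On $|\xi|=1$, the symbol $H_0-H_\infty$ and its first derivatives are $O(\rho_0)$. In Case II, this section is applied to the scalar symbols $\pm p_{u_0}$ and $\pm p_\infty$.

\subsection{Basic properties of rays}
Let $\Sigma_\infty$ be the compact set of pairs $(\theta,\tau)$ such that $\tau$ is an eigenvalue of $H_\infty(\theta)$.

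\begin{lemma}[Directions of propagation]\label{lem:charts}
There are $c,\delta_0>0$, finitely many unit vectors $\omega_k$, and open sets $\Omega_k\times I_k\subset\Sph\times\R$ covering $\Sigma_\infty$, with the following property. Let $\theta\in\Omega_k$, and let Hermitian matrices $H'$ and $G=(G_1,\dots,G_d)$ be within $\delta_0$ of $H_\infty(\theta)$ and $\rd_\xi H_\infty(\theta)$. Then $\brk{\omega_k\cdot G\,v,v}\ge c|v|^2$ on the spectral subspace of $H'$ associated with $I_k$.
\end{lemma}

\begin{proof}
Let $(\theta,\tau)\in\Sigma_\infty$. The convex hull of the corresponding vectors $X$ is compact. It omits $0$, for otherwise a constant curve would be a ray. Hence, for some $\omega$, the form $\omega\cdot\rd_\xi H_\infty(\theta)$ is positive definite on the eigenspace. Choose an interval $I\ni\tau$ whose closure contains no other eigenvalue. The spectral projection for $I$ is continuous near the matrix $H_\infty(\theta)$, so positivity persists under small perturbations. Now use the compactness of $\Sigma_\infty$.
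\end{proof}

We fix real functions $\phi_k\in C_c^\infty(\Omega_k\times I_k)$ with $\sum\phi_k^2\le1$ everywhere and $\sum\phi_k^2=1$ near $\Sigma_\infty$.

Let $\cG_R$ be the set of pairs $(z,V)$, where $z\in\Sigma$ has $|x|\le R$ and $V$ is in the convex hull of the $V(z,v)$, all for the symbol $H_0$. By Carath\'eodory's theorem, $\cG_R$ is a compact subset of $\R^{2d+1}\times\R^{2d+1}$. A Lipschitz curve in $\R^{2d+1}$ is a \emph{$\delta$-ray} if the essential supremum of $\operatorname{dist}((z,\dot z),\cG_R)$ is less than $\delta$.

\begin{lemma}[Limits of approximate rays]\label{lem:closure}
Fix $R$. A sequence of $\delta_j$-rays on a compact interval, with $\delta_j\to0$, has a subsequence converging uniformly to a ray in $\{|x|\le R\}$.
\end{lemma}

\begin{proof}
The Arzel\`a--Ascoli theorem gives a Lipschitz limit $z$ in $\Sigma$. Fix $t$ and $\eta>0$. Since $\cG_R$ is compact, for large $j$ and almost all $t'$ near $t$ the vector $\dot z_j(t')$ is within $\eta$ of the fiber of $\cG_R$ over $z(t)$. The fiber is convex, so the same holds for the difference quotients of $z_j$, and then of $z$, near $t$. Thus $\dot z(t)$ lies in the fiber whenever it exists.
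\end{proof}

\subsection{Quantification of the assumptions}

\begin{proposition}\label{prop:rays}
The following statements hold.
\begin{enumerate}
\item For every $R$ there is $L_R$ such that two visits of a ray to $\{|x|\le R\}$ are at most $L_R$ apart in time.
\item The supremum $A_0$ of $\int\rho_0(x(t))\,dt$ over all rays is finite.
\item $H_u$ is nontrapping for all $u$ sufficiently close to $u_0$ in $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Along rays, $|\dot x|\le C$ and $|\dot\theta|+|\dot\tau|\le C\rho_0$. Take $R_0$ so large that, for $|x|\ge R_0$, the matrices $H_0,\rd_\xi H_0$ are within $\delta_0/2$ of their limits, and $\sum\phi_k^2=1$ in a fixed neighborhood of each $(\theta,\tau)$ with $(x,\theta,\tau)\in\Sigma$.

A piece of a ray in $\{|x|\ge R_0\}$ starts with $(\theta,\tau)\in\supp\phi_k$ for some $k$. As long as $(\theta,\tau)$ stays in $\Omega_k\times I_k$, Lemma~\ref{lem:charts} and \eqref{eq:slab} give
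\begin{equation}\label{eq:excursion}
\omega_k\cdot\dot x\ge c,\qquad \int\rho_0(x(t))\,dt\le\frac{2\pi}c\nrm{\one_{|x|\ge R_0}\rho_0}_\slab .
\end{equation}
If $R_0$ is large, the second bound prevents $(\theta,\tau)$ from leaving $\Omega_k\times I_k$. We fix such an $R_0$. Then \eqref{eq:excursion} holds on the entire piece.

For $R\ge R_0$, an excursion which leaves $\{|x|\le R\}$ and returns therefore lasts at most $2R/c$. Between two visits to this ball, the ray stays in $\{|x|\le R'\}$ with $R'=R+2CR/c$. If (1) failed, Lemma~\ref{lem:closure} and a diagonal argument would produce a bounded ray on $[0,\infty)$. Statement (2) follows from (1) with $R=R_0$, together with \eqref{eq:excursion} for the at most two remaining pieces.

By \eqref{eq:Z}, the argument for \eqref{eq:excursion} applies with the same $R_0$ to $H_u$ when $u$ is near $u_0$. A bounded ray of $H_u$ on $[0,\infty)$ then visits $\{|x|\le R_0\}$ at arbitrarily large times, so it eventually stays in $\{|x|\le R_0'\}$. Suppose that such rays exist for a sequence $u_j\to u_0$. Limits of unit eigenvectors of $H_{u_j}$ are eigenvectors of $H_0$, so the final parts of these rays are $\delta_j$-rays with $\delta_j\to0$. Lemma~\ref{lem:closure} again gives a bounded ray of $H_0$, and this proves (3).
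\end{proof}

\subsection{Escape functions of uniformly bounded size}

\begin{proposition}\label{prop:escape}
Let $A=2A_0+2$. For every $R$ there is a smooth function $q(x,\theta,\tau)$ such that
\[
0\le q\le A,\qquad Vq(z)\ge\rho_0(x)\quad\text{for all }(z,V)\in\cG_{2R}.
\]
\end{proposition}

\begin{proof}
Consider $\delta$-rays relative to $\cG_{2R}$. By Lemma~\ref{lem:closure} and Proposition~\ref{prop:rays}, we can fix $\delta$ so small that they all have duration at most $L_{2R}+1$ and satisfy $\int\rho_0\,dt\le A_0+1$. For $z\in\R^{2d+1}$, let $q_0(z)$ be the supremum of $\int\rho_0\,dt$ over the $\delta$-rays ending at $z$, and let $q_0(z)=0$ if there are none. Small translates of a $\delta$-ray are $\delta$-rays, so $q_0$ is lower semicontinuous.

Let $(z,V)\in\cG_{2R}$ and $|z'-z|<\delta/2$. A $\delta$-ray ending at $z'$ may be continued for a short time with constant velocity $V$. Hence, regarding $\rho_0$ as a function of $z$,
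\[
q_0(z'+tV)\ge q_0(z')+\int_0^t\rho_0(z'+t'V)\,dt'
\]
for small $t>0$, uniformly in $z'$. Convolve with a nonnegative mollifier $\eta$ supported in the ball of radius $\delta/2$, and differentiate at $t=0$. We find $V(q_0*\eta)(z)\ge(\rho_0*\eta)(z)$. The right side is at least $\rho_0(x)/2$ if the support of $\eta$ is small. Take $q=2q_0*\eta$.
\end{proof}

\section{Precise formulation and proof of the main theorem}\label{sec:lwp}

\subsection{Precise formulation}
Fix an even integer $s_0\ge k_0+2m+2d$ such that
\begin{equation}\label{eq:s0}
\nrm{\brk x^{\sigma'}f}_{H^r}\lesssim\nrm f_{\cH^{s_0}},\qquad r=k_0+d+2m .
\end{equation}
When $\sigma>0$, it suffices that $\sigma(1-r/s_0)>\sigma'$, as one sees by interpolating between $L^2$ and $H^{s_0}$ on each dyadic annulus.

\begin{theorem}[Main theorem]\label{thm:precise}
Let $u_0\in\cH^{s_0}$ satisfy the remaining assumptions of Theorem~\ref{thm:system} or~\ref{thm:scalar}, and let $s>s_0$. There are $\delta,T>0$ such that the following holds for data $\varphi\in\cH^s$ with $\nrm{\varphi-u_0}_{\cH^{s_0}}<\delta$.
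\begin{enumerate}
\item {\bf Existence and uniqueness.} There is a solution $u\in C([0,T];\cH^s)$ with $u(0)=\varphi$. It is unique in $C([0,T'];H^{s_0})$ for each $T'\le T$.
\item {\bf Continuous dependence.} The map $\varphi\mapsto u$ is continuous from $\cH^s$ to $C([0,T];\cH^s)$.
\item {\bf Weak Lipschitz dependence.} The same map is Lipschitz from $L^2$ to $C([0,T];L^2)$.
\item {\bf Persistence.} Each $u(t)$ satisfies the nontrapping assumption. If $\varphi\in\cH^{s'}$ with $s'>s$, then $u\in C([0,T];\cH^{s'})$.
\end{enumerate}
\end{theorem}

\subsection{The linear estimate}
The following result is proved in Section~\ref{sec:linear}.

\begin{proposition}\label{prop:linear}
Let $u_0$ be as above, and let $s\ge0$ be even. There are $\eps,C>0$ with the following property. Suppose that $T\le1$ and that $u\in C^1([0,T];H^\infty)$ satisfies
\begin{equation}\label{eq:close}
\nrm{u(0)-u_0}_Z+\int_0^T\nrm{\rd_tu}_Z\,dt<\eps .
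\end{equation}
Then for all $\nu\in[0,1]$ and $v\in C([0,T];H^{2m})\cap C^1([0,T];L^2)$,
\[
\nrm v_{L^\infty L^2}\le C\big(\nrm{v(0)}+\nrm{(\rd_t-L^{(s)}_u+\nu\Lambda^{2m})v}_{L^1L^2}\big).
\]
\end{proposition}

\subsection{Proof of local wellposedness}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
We use the viscous approximation
\begin{equation}\label{eq:viscous}
\rd_tu=F(j^mu)-\nu\Lambda^{2m}u,\qquad 0\le\nu\le1,\quad 0\le t\le1 .
\end{equation}
When applying Taylor's formula, we extend $F$ smoothly from the relevant compact subset of $\cO$.

\step{Step 1: Propagation of decay}
This step is needed only when $\sigma>0$. Let $u\in C([0,T];H^{s_0})$ solve \eqref{eq:viscous}, with $u(0)\in\cH^{s_0}$. For $0<\eta\le1$, let $\varpi=\brk x^\sigma\brk{\eta x}^{-\sigma}$. The derivatives of $\varpi$ of positive order are bounded, and $|\rd^\alpha\varpi^{1/2}|\lesssim\varpi^{1/2}$, uniformly in $\eta$. Moving all derivatives onto one factor gives $\nrm{\varpi^{1/2}f}^2_{H^{m+d}}\lesssim\nrm{\varpi f}\nrm f_{H^{s_0}}$. By Sobolev's inequality,
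\begin{equation}\label{eq:bilinear}
\big\Vert\varpi\,|j^mf|\,|j^mf'|\big\Vert\lesssim\big(\nrm{\varpi f}\,\nrm f_{H^{s_0}}\nrm{\varpi f'}\,\nrm{f'}_{H^{s_0}}\big)^{1/2}.
\end{equation}
Write $F(j^mu)=\ell(0,D)u+Q(j^mu)$, where $Q$ vanishes quadratically at $0$, and let $\mathcal A=\ell(0,D)-\nu\Lambda^{2m}$. Then
\[
(\rd_t-\mathcal A)(\varpi u)=[\varpi,\mathcal A]u+\varpi Q(j^mu).
\]
The operators $e^{t\mathcal A}$ are uniformly bounded on $L^2$ by assumption (1). By \eqref{eq:bilinear}, the right side has norm at most $C(1+\nrm{\varpi u})$, where $C$ depends on $\nrm u_{L^\infty H^{s_0}}$. Apply Gr\"onwall's inequality and let $\eta\to0$ to obtain
\begin{equation}\label{eq:decay}
\nrm{\brk x^\sigma u}_{L^\infty L^2}\le C(1+\nrm{\brk x^\sigma u(0)}).
\end{equation}
Duhamel's formula then shows that $\brk x^\sigma u\in C([0,T];L^2)$. For two solutions with the same $\nu$ which are bounded in $\cH^{s_0}$, the same formula and \eqref{eq:bilinear} give
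\begin{equation}\label{eq:decaydiff}
\nrm{\brk x^\sigma(u-u')}_{L^\infty L^2}\lesssim\nrm{\brk x^\sigma(u-u')(0)}+\nrm{u-u'}^{1/2}_{L^\infty H^{s_0}} .
\end{equation}

\step{Step 2: Bounds independent of the viscosity}
Fix an even $s_1\ge s+1$. Take $\eps$ so small that Proposition~\ref{prop:linear} applies with the indices $0,s_0,s_1$, and that Proposition~\ref{prop:rays}(3) applies on the $\eps$-ball of $Z$ around $u_0$. Let $\varphi\in H^\infty$ satisfy $\nrm{\varphi-u_0}_{\cH^{s_0}}\le\delta_1$, with $\delta_1$ small.

For $\nu>0$, the operator $e^{-\nu t\Lambda^{2m}}$ gains $m$ derivatives at a cost $(\nu t)^{-1/2}$. The usual contraction argument therefore gives an $H^\infty$ solution of \eqref{eq:viscous}. It continues as long as it is bounded in $H^{s_0}$ and $j^mu$ stays in a compact subset of $\cO$. While \eqref{eq:close} holds, we apply Proposition~\ref{prop:linear} to $v=\Lambda^{s_i}u$. With Lemma~\ref{lem:tame} and Gr\"onwall's inequality, this yields
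\begin{equation}\label{eq:tame}
\nrm u_{L^\infty H^{s_i}}\le C\nrm\varphi_{H^{s_i}},\qquad i=0,1 .
\end{equation}
By \eqref{eq:decay}, \eqref{eq:s0} and the equation, we then have $\nrm{\rd_tu}_Z\le C$, independently of $\nu$ and $\varphi$. The left side of \eqref{eq:close} is thus at most $C(\delta_1+T)$. Fix $\delta_1$ and $T$ so that this is less than $\eps/2$. By continuity, the solution exists on $[0,T]$ and obeys \eqref{eq:close} and \eqref{eq:tame} there.

\step{Step 3: Differences}
Let $u$ be a solution from Step 2, and let $u'\in C([0,T'];H^{s_0})$ be any solution with viscosity $\nu'\in[0,1]$, where $T'\le T$. The difference $v=u'-u$ satisfies
\[
\rd_tv-L_uv=O(|j^mv|^2)+\nu\Lambda^{2m}u-\nu'\Lambda^{2m}u' .
\]
By \eqref{eq:bilinear} with $\varpi=1$, the quadratic term has norm $O(\nrm v)$. Proposition~\ref{prop:linear} gives
\begin{equation}\label{eq:diff}
\nrm{u'-u}_{L^\infty L^2}\le C\big(\nrm{u'(0)-u(0)}+\nu+\nu'\big).
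\end{equation}
The constant is uniform when $u'$ also comes from Step 2. Hence the viscous solutions converge as $\nu\to0$, in $C([0,T];H^r)$ for every $r<s_1$, to a solution of \eqref{eq:main}. The limit obeys \eqref{eq:tame}, and \eqref{eq:diff} with $\nu=0$.

\step{Step 4: General data and continuous dependence}
We use the standard frequency envelope argument, as in \cite{MMT,JO}. Let $P_i$ be the inhomogeneous Littlewood--Paley projections. The operators $P_{\le j}$ are uniformly bounded on $\cH^{s_0}$ and converge strongly to the identity. For small $\delta$ and all $j\ge j_0$, Step 3 therefore provides a solution $u_j$ with datum $P_{\le j}\varphi$. With $c_j=\sum_i2^{-|i-j|}\nrm{P_i\varphi}_{H^s}$, we have
\[
\nrm{u_{j+1}-u_j}_{L^\infty L^2}\lesssim2^{-sj}c_j,\qquad \nrm{u_j}_{L^\infty H^{s_1}}\lesssim2^{(s_1-s)j}c_j .
\]
It follows that $\nrm{P_i(u_{j+1}-u_j)}_{L^\infty H^s}\lesssim2^{-|i-j|}c_j$. So $u_j$ converges in $C([0,T];H^s)$ to a solution $u$, and
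\[
\nrm{u-u_J}_{L^\infty H^s}^2\lesssim\sum_{j\ge J}c_j^2 .
\]
The right side tends to zero uniformly for $\varphi$ in a compact subset of $H^s$. Each map $\varphi\mapsto u_J$ is continuous into $C([0,T];H^s)$, by interpolation between \eqref{eq:tame} and \eqref{eq:diff}. Together with Step 1, this proves existence and (2). Uniqueness and (3) follow from \eqref{eq:diff}, applied to $u_j$, on letting $j\to\infty$.

\step{Step 5: Persistence}
We have $\nrm{u(t)-u_0}_Z\le\eps/2$, so $u(t)$ is nontrapping. Apply Steps 1--4 with the exponent $s'$ and with each $u(t)$ in place of $u_0$. Finitely many of the resulting $\cH^{s_0}$-balls cover the compact trajectory. Their lifespans do not depend on the $H^{s'}$ norm of the data. By uniqueness, $\cH^{s'}$ regularity reaches time $T$ in finitely many steps.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:auto}]
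Case (a) is Proposition~\ref{prop:rays}(3) at the datum $0$. In case (b), $H_{u_0}=H_\infty$. In case (c), $\theta=\pm1$ and the sign of $\tau$ are constant along a ray, while $\theta\dot x=m\tau$ stays away from zero. In case (d), $\omega\cdot\dot x$ has a positive lower bound on bounded sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:map}]
Embed $\mathcal N$ in $\R^{2a}$, with $y_0=0$ and normal bundle $\mathcal E$. Choose a complex vector bundle $\mathcal E'$ with $T\mathcal N\oplus\mathcal E'\cong\C^{a'}$. Then $\mathcal E\oplus\R^{2a'}\cong\R^{2a}\oplus\mathcal E'$. After enlarging the ambient space, we may thus assume that the normal bundle is complex. Give it a Hermitian metric and a unitary connection.

A map $\mathbf u$ into a tubular neighborhood of $\mathcal N$ is a pair $(u,\zeta)$, where $\zeta$ is a section of the normal bundle along $u$. Supplement \eqref{eq:map} by $\nabla_t\zeta=i\Delta_u^l\zeta$. In ambient coordinates, the resulting system is
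\[
\rd_t\mathbf u=\tilde J(\mathbf u)\Delta^l\mathbf u+\text{terms of order at most }2l-1,
\]
where $\tilde J=J\oplus i$ in the splitting given by the connection. The direct sum of the two metrics is a symmetrizer, and assumption (1) holds by the skew-adjointness hypothesis. The eigenvalues are $\pm|\xi|^{2l}$, with constant multiplicity, so the rays are straight lines. Theorem~\ref{thm:precise} applies to the datum $(u_0,0)$, and the first component of the solution solves \eqref{eq:map}. Uniqueness follows because every solution $u$ of \eqref{eq:map} gives the solution $(u,0)$.
\end{proof}

\section{Analysis of the linearized system}\label{sec:linear}

It remains to prove Proposition~\ref{prop:linear}.

\subsection{Assumptions, parameters and conventions}
Replacing $u$ by $\chi_\lambda u$, and letting $\lambda\to\infty$ in the final estimate, we may assume that $u$ has compact support in $x$. Define
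\[
\rho_1=\Big(\sup_{t}|j^{k_0}(u(t)-u_0)|^\iota\Big)^\sharp,\qquad \rho=\rho_0+\rho_1 .
\]
By \eqref{eq:close}, \eqref{eq:Z} and the fundamental theorem of calculus, $\nrm{\rho_1}_\slab\lesssim\eps$. Proposition~\ref{prop:symm} applies at each time with this weight, with bounds which are uniform for small $\eps$. Let $b_0=B(j^{m+1}u_0,\xi)$. Fix $C_0$ such that $|b_0|\le C_0\rho_0$ on $|\xi|=1$, and put $K=3C_0+1$.

The remaining parameters are fixed in the order
\[
C_1\ \to\ C_2\ \to\ C_3\ \to\ R\ \to\ \eps .
\]
Constants denoted by $C$ depend on none of them. Constants denoted by $C_*$, and the threshold implicit in the words ``for large $\xi$'', may depend on all of them, but not on $u$ or $t$.

\subsection{Renormalization in the exterior}
In Case II, the construction of this subsection is carried out separately for the two diagonal entries. Let
\[
\tilde\rho_0=(\one_{|x|\ge\sqrt R}\,\rho_0)^\sharp,\qquad \tilde\rho=\tilde\rho_0+\rho_1 .
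\]
Then $\nrm{\tilde\rho_0}_\slab\to0$ as $R\to\infty$. Moreover, $\rho\le\tilde\rho$ for $|x|\ge\sqrt R$, and $\rho\le C_*\tilde\rho$ everywhere. Define
\begin{gather*}
\gamma_k(r)=\frac{C_1}R\brk{r/R}^{-2}+C_3\big(\tilde\rho_0^{[\omega_k]}+\rho_1^{[\omega_k]}\big)(r),\qquad
g_k(x)=\exp\Big(-\int_0^{x\cdot\omega_k}\gamma_k\Big),\\
w^\out(x,\theta,\tau)=1+\sum_k\phi_k(\theta,\tau)^2\big(g_k(x)-1\big).
\end{gather*}
We always take $R$ so large and $\eps$ so small that $\int\gamma_k\le\Gamma:=\pi C_1+1$. Then $g_k$ and $w^\out$ take values in $[e^{-\Gamma},e^\Gamma]$, and all their derivatives are bounded in terms of $C_1$ alone. We have $\nabla g_k=-\mu_k\omega_k$, where
\[
\mu_k(x)=\gamma_k(x\cdot\omega_k)g_k(x)\ge e^{-\Gamma}C_3\tilde\rho(x)
\]
is a weight. With $\Phi_k(\xi)=\phi_k(\xi,h_\infty(\xi))$, set
\[
\cW_\infty=1+\sum_k\Phi_k(D)(g_k-1)\Phi_k(D),\qquad \cM_\infty=i[\cW_\infty,h_\infty(D)] .
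\]
By Proposition~\ref{prop:calculus}, $\cW_\infty=\Op(W_\infty+N_\infty)$. Here $W_\infty=w^\out(x,\xi,h_\infty)$, and $N_\infty\in S^{-1}$ is Hermitian, with bounds depending only on $C_1$ and with
\begin{equation}\label{eq:Ninfty}
N_\infty=\frac1{2i}\sum_k[\rd_\xi\Phi_k,\Phi_k]\cdot\nabla g_k \mod S^{-2}.
\end{equation}
Modulo $S^{m-2}$, the symbol of $\cM_\infty$ is
\[
M_\infty=\Re\{W_\infty,h_\infty\}+i[N_\infty,h_\infty].
\]

\begin{lemma}\label{lem:exterior}
Let $\kappa=\frac14ce^{-\Gamma}C_3$. Then
\begin{equation}\label{eq:exterior}
\brk{\cM_\infty v,v}\ge\kappa\nrm v_{\tilde\rho}^2-C_*\nrm v^2 .
\end{equation}
Moreover, $M_\infty\ge\kappa\tilde\rho\brk\xi^{m-1}$ for $|x|\le6R$ and large $\xi$.
\end{lemma}

\begin{proof}
The multipliers $\Phi_k(D)$ commute with $h_\infty(D)$, so
\[
\cM_\infty=\sum_k\Phi_k(D)\,i[g_k,h_\infty(D)]\,\Phi_k(D).
\]
Expand the commutator until the remainder is in $S^0$. Each term contains a derivative of $g_k$, and hence
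\begin{equation}\label{eq:comm}
i[g_k,h_\infty(D)]=\Op(\mu_k\,\omega_k\cdot\rd_\xi h_\infty)\mod\Op(S^{m-2}_{\mu_k}+S^0).
\end{equation}
Let $\Pi_k(\xi)$ be the spectral projection of $h_\infty/|\xi|^m$ for $I_k$ if $\xi/|\xi|\in\Omega_k$, and zero otherwise. For large $\xi$ we have $\sum\Phi_k^2=1$, and Lemma~\ref{lem:charts} gives $\omega_k\cdot\rd_\xi h_\infty\ge c|\xi|^{m-1}$ on the range of $\Pi_k$. This range contains that of $\Phi_k$. Since $\tilde\rho\ge C_*^{-1}$ for $|x|\le6R$, the pointwise assertion follows.

Now take a real smooth function $\psi_k(\theta,\tau)$ which vanishes on $\supp\phi_k$ and equals $1$ outside $\Omega_k\times I_k$. Put $\Psi_k=\psi_k(\xi,h_\infty)$. Then $\Psi_k\Phi_k=0$, and $\Psi_k^2\ge1-\Pi_k$ for $|\xi|\ge1$. For a large constant $C$ and large $\xi$,
\[
\omega_k\cdot\rd_\xi h_\infty+C\brk\xi^{m-1}\Psi_k^2\ge\tfrac c2\brk\xi^{m-1}.
\]
Adding $C\Psi_k(D)\Op(\mu_k\brk\xi^{m-1})\Psi_k(D)$ to \eqref{eq:comm} does not change the quadratic form at $\Phi_k(D)v$. Lemma~\ref{lem:hf}, with the weight $\mu_k$, therefore gives
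\[
\brk{\cM_\infty v,v}\ge\frac c3\sum_k\nrm{\Phi_k(D)v}^2_{\mu_k}-C_*\nrm v^2\ge\frac{4\kappa}3\sum_k\nrm{\Phi_k(D)v}^2_{\tilde\rho}-C_*\nrm v^2 .
\]
The last sum is the quadratic form of an operator whose symbol is $\tilde\rho\brk\xi^{m-1}$ modulo $S^{m-2}_{\tilde\rho}$. Another application of Lemma~\ref{lem:hf} proves \eqref{eq:exterior}.
\end{proof}

\subsection{Localized renormalization in the interior}
The following identity replaces diagonalization.

\begin{lemma}\label{lem:algebra}
Let $w$ be real and smooth, and $W_0=w(x,\xi,H_0(x,\xi))$. For $z\in\Sigma$ and a corresponding unit eigenvector $v$,
\[
\Re\brk{\{W_0,H_0\}v,v}=-V(z,v)w .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the Hermitian matrix obtained by applying to $H_0(x,\theta)$ the divided difference $\tau'\mapsto(w(x,\theta,\tau')-w(x,\theta,\tau))/(\tau'-\tau)$. For any first derivative $\rd$ in $x$ or $\xi$,
\[
(\rd W_0)v=(\rd w)(z)\,v+Y(\rd H_0)v .
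\]
This is a case of the Daleckii--Krein formula. It follows from the Leibniz rule when $w$ is a polynomial in $\tau$, and in general by approximation. Therefore
\[
\brk{\{W_0,H_0\}v,v}=-\Xi\cdot\rd_\xi w-X\cdot\rd_xw+\sum_j\big(\brk{\rd_{x_j}H_0v,Y\rd_{\xi_j}H_0v}-\brk{\rd_{\xi_j}H_0v,Y\rd_{x_j}H_0v}\big).
\]
The sum is purely imaginary.
\end{proof}

We now define the principal symbol $W$. In Case I, we take $q$ from Proposition~\ref{prop:escape} and set
\[
w=e^{-K\chi_Rq}\,w^\out,\qquad W=w(x,\xi,h).
\]

In Case II, let $V$ be the vector field of the rays of $p_{u_0}$, regarded as a $C^1$ field on $\R^d\times\Sph$, and regard $q$ as a function on this space. Let $\beta_1,\beta_2$ be the entries \eqref{eq:caseII} of $b_0$. Integrating along the ray through a point, as in \cite{KPV98,JO}, we define
\[
\psi=\int_{-\infty}^0(2\chi_{2R}\Re\beta_1)(x(t),\theta(t))\,dt .
\]
By Proposition~\ref{prop:rays}, $\psi$ is $C^1$ and $|\psi|\le2C_0A_0$. Also, $V\psi=2\Re\beta_1$ for $|x|\le2R$. Write $h=\diag(h_+,h_-)$, and let $w^\out_\pm$ be the exterior functions for $\pm p_\infty$. We set
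\[
f=\chi_Re^{-Kq},\qquad w_\pm=e^{-\chi_R\psi\pm f}\,w_\pm^\out(x,\xi,h_\pm),\qquad W=\diag(w_+,w_-).
\]

In both cases, $W$ is positive and commutes with $h$. Let $W_0$ be the homogeneous symbol obtained from $W$ by replacing $h$ with $H_0$ and $\rho_1$ with $0$.

\begin{lemma}\label{lem:interior}
If $C_1$, then $C_3$, and then $R$ are chosen sufficiently large, then
\[
\Re\brk{(\{W_0,H_0\}-2W_0b_0)v,v}>0
\]
for $|x|\le2R$, $|\xi|=1$, and every eigenvector $v$ of $H_0(x,\xi)$.
\end{lemma}

\begin{proof}
Here $\rho_1=0$, and $o(1)$ refers to $R\to\infty$ with $C_1,C_3$ fixed.

\step{Step 1: The exterior factor}
We have
\[
-Vw^\out=\sum_k\phi_k^2\,g_k\,\gamma_k(x\cdot\omega_k)\,\omega_k\cdot X-\sum_k(g_k-1)V(\phi_k^2),\qquad |V(\phi_k^2)|\le C\rho_0 .
\]
For $|x|\ge R_0$, Lemma~\ref{lem:charts} shows that the first sum is at least $c\,w^\out\min_k\gamma_k(x\cdot\omega_k)$. For $|x|\le R_0$ it is $o(1)\rho_0$, because $\sup\gamma_k=o(1)$. Furthermore, $g_k=1+o(1)$ uniformly for $|x|\le\sqrt R$. Hence
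\begin{equation}\label{eq:wout}
-V\log w^\out\ge
\begin{cases}
-o(1)\rho_0,&|x|\le\sqrt R,\\[2pt]
\dfrac{cC_1}{5R}+(cC_3-Ce^{2\Gamma})\rho_0,&\sqrt R\le|x|\le2R .
\end{cases}
\end{equation}

\step{Step 2: Case I}
By Lemma~\ref{lem:algebra}, for a unit vector $v$ the quantity in question, divided by $w$, equals
\[
-V\log w-2\Re\brk{b_0v,v}\ge K\chi_R\rho_0-\frac{CKA}R\one_{|x|\ge R}-2C_0\rho_0-V\log w^\out .
\]
For $|x|\le\sqrt R$, this is at least $(K-2C_0-o(1))\rho_0>0$. In the remaining region it is positive once $cC_1>5CKA$ and $cC_3>Ce^{2\Gamma}+2C_0$. The choice of $C_1$ is possible because $A$ does not depend on $R$.

\step{Step 3: Case II}
We show that the whole matrix is positive definite. By \eqref{eq:caseII}, the matrix $W_0^{-1/2}\Re(\{W_0,H_0\}-2W_0b_0)W_0^{-1/2}$ has diagonal entries
\[
d_\pm=-Vf\pm\big(V(\chi_R\psi)-2\Re\beta_1\big)\mp V\log w^\out_\pm,
\]
and its off-diagonal entries have modulus
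\[
d_0=2|\beta_2|\,\big|\sinh\big(f+\tfrac12\log(w_+^\out/w_-^\out)\big)\big| .
\]
The rays of $\pm p_{u_0}$ have velocity $\pm V$, so \eqref{eq:wout} applies to the last term of $d_\pm$.

For $|x|\le\sqrt R$, we have $e^{-KA}\le f\le1$ and $w_\pm^\out=1+o(1)$. Thus
\[
d_\pm\ge(Kf-o(1))\rho_0,\qquad d_0\le(3C_0f+o(1))\rho_0,
\]
and $d_\pm>d_0$ for large $R$. For $\sqrt R\le|x|\le2R$,
\[
d_\pm\ge\frac{cC_1/5-C(1+2C_0A_0)}R+(cC_3-Ce^{2\Gamma}-2C_0)\rho_0,\qquad d_0\le2C_0\sinh(1+\Gamma)\,\rho_0 .
\]
Again $d_\pm>d_0$, if $C_1$ and then $C_3$ are large.
\end{proof}

The conclusion is a strict inequality on a compact set. In Case II, once $R$ is fixed, we may therefore replace $q$ and $\psi$ by smooth functions which are close to them in $C^1$ on $\{|x|\le2R\}$. In both cases, we then have $W\in S^0$ and $W-W_\infty\in S^0_\rho$, with bounds $C_*$ for the seminorms that we use.

\subsection{Proof of Proposition~\ref{prop:linear}}

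\step{Step 1: Choice of the parameters}
Fix $C_1$ as in Lemma~\ref{lem:interior}, and let
\[
M=\Re\{W,h\}-2\Re(Wb)+i[N_\infty,h].
\]
For $|x|\ge2R$ we have $W=w^\out(x,\xi,h)$. The bounds for $w^\out$ and $N_\infty$ depend only on $C_1$, while $h-h_\infty\in S^m_\rho$ and $b\in S^{m-1}_\rho$. Hence there is $C_2$, independent of $C_3$, $R$ and $\eps$, such that
\begin{equation}\label{eq:tail}
|M-M_\infty|\le C_2\rho\brk\xi^{m-1}\le C_2\tilde\rho\brk\xi^{m-1}\qquad\text{for }|x|\ge2R,\ |\xi|\ge1 .
\end{equation}
Choose $C_3$ as in Lemma~\ref{lem:interior}, and also so large that $\kappa\ge C_2+1$. Then fix $R$.

\step{Step 2: Interaction between eigenspaces}
Replace $u$ by $u_0$ and $\rho_1$ by $0$ in the formula for $M$, and let $M_0(x,\theta)$ be the limit of $|\xi|^{1-m}M$ as $\xi\to\infty$ in the direction $\theta$. This is the continuous function
\[
M_0=\Re\{W_0,H_0\}-2\Re(W_0b_0)+i[N^0_\infty,H_0],
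\]
where $N_\infty^0$ is the leading homogeneous part of \eqref{eq:Ninfty}. The quadratic form of a commutator with $H_0$ vanishes on the eigenvectors of $H_0$. By Lemma~\ref{lem:interior}, $M_0$ is therefore positive on each eigenspace when $|x|\le2R$. For $2R\le|x|\le3R$, the matrix $M_0$ is positive definite by Lemma~\ref{lem:exterior} and the pointwise bound \eqref{eq:tail}, which also holds for $u_0$.

At a fixed point, the map $N\mapsto i[N,H_0]$ sends the Hermitian matrices onto those whose diagonal blocks, relative to the eigenspaces, vanish. So at each point with $|x|\le2R$ there is a Hermitian $N$ with $M_0+i[N,H_0]>0$. For $2R<|x|\le3R$ we take $N=0$. This inequality is open in $(x,\theta)$ and convex in $N$. A partition of unity thus gives a smooth Hermitian $N(x,\theta)$, supported in $\{|x|<3R\}$, such that
\[
M_0+i[N,H_0]>0\qquad\text{for }|x|\le3R .
\]
Extend $N$ to be homogeneous of degree $-1$. As $|\xi|\to\infty$ and $\eps\to0$, the matrix $|\xi|^{1-m}(M+i[N,h])$ converges to $M_0+i[N,H_0]$, uniformly for $|x|\le3R$ and uniformly in $u$ and $t$. We can therefore fix $\eps$ so that
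\begin{equation}\label{eq:inside}
M+i[N,h]\ge C_*^{-1}\brk\xi^{m-1}\qquad\text{for }|x|\le3R\text{ and large }\xi .
\end{equation}

\step{Step 3: The operator inequality}
Define
\[
\cW=\cW_\infty+\Op(W-W_\infty+N),\qquad \cM=-2\Re(\cW\tilde L).
\]
We claim that
\begin{equation}\label{eq:claim}
\brk{\cM v,v}\ge-C_*\nrm v^2 .
\end{equation}
In the identity
\[
\cW\tilde L+i\cW_\infty h_\infty(D)=(\cW-\cW_\infty)\tilde L+\cW_\infty\big(\tilde L+ih_\infty(D)\big),
\]
each product on the right has a factor in a class with the weight $\rho$. The terms of order $m$ add up to $-i(Wh-W_\infty h_\infty)$, which is skew-Hermitian. Hence, by \eqref{eq:tildeL} and Proposition~\ref{prop:calculus},
\[
\cM-\cM_\infty=\Op\big(M-M_\infty+i[N,h]\big)\mod\Op S^{m-2}_\rho .
\]
Let $\zeta=1-\chi_{3R}$. Since $1-\zeta$ has compact support,
\[
\cM_\infty-\zeta\cM_\infty\zeta=\Op\big((1-\zeta^2)M_\infty\big)\mod\Op S^{m-2}_\rho .
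\]
Apply \eqref{eq:exterior} to $\zeta v$, and recall that $\rho\le C_*\tilde\rho$. We obtain
\[
\brk{\cM v,v}\ge\Re\brk{\Op(a+a')v,v}-C_*\nrm v^2,
\]
where $a'\in S^{m-2}_{\tilde\rho}$ and
\[
a=M-M_\infty+i[N,h]+(1-\zeta^2)M_\infty+\kappa\zeta^2\tilde\rho\brk\xi^{m-1}\in S^{m-1}_{\tilde\rho}.
\]
For $|x|\le3R$, we have $a=M+i[N,h]$, and \eqref{eq:inside} applies. For $|x|\ge3R$, we have $N=0$. There, \eqref{eq:tail} and Lemma~\ref{lem:exterior} give $a\ge(\kappa-C_2)\tilde\rho\brk\xi^{m-1}$ for large $\xi$. Thus
\[
\Re(a+a')\ge C_*^{-1}\tilde\rho\brk\xi^{m-1}\qquad\text{for all }x\text{ and large }\xi .
\]
Lemma~\ref{lem:hf} proves \eqref{eq:claim}. The derivatives of $q$, $\psi$ and $N$ have affected only the constants $C_*$ and the frequency threshold.

\step{Step 4: Conclusion}
The self-adjoint operator $E\cW E$ has the uniformly positive principal symbol $\bS^{1/2}W\bS^{1/2}$. By Lemma~\ref{lem:hf}, with the weight $1$ and $r=0$, we can choose $C_*'$ so that
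\[
\mathcal Q=E\cW E+C_*'\Lambda^{-2m}\qquad\text{satisfies}\qquad C_*^{-1}\le\mathcal Q\le C_* .
\]
The same lemma with $r=m$ gives $\Re(\mathcal Q\Lambda^{2m})\ge-C_*$. Proposition~\ref{prop:symm} and \eqref{eq:claim}, applied to $Ev$, give $\Re(\mathcal QL^{(s)}_u)\le C_*$. Finally, $\mathcal Q$ depends on time only through $j^mu$, in the symbols of $E$ and $W$. So $\rd_t\mathcal Q$ has operator norm at most $C_*\nrm{\rd_tu}_Z$. Altogether,
\[
\frac{d}{dt}\brk{\mathcal Qv,v}\le C_*\big(1+\nrm{\rd_tu}_Z\big)\brk{\mathcal Qv,v}+C_*\nrm v\,\nrm{(\rd_t-L_u^{(s)}+\nu\Lambda^{2m})v}.
\]
Gr\"onwall's inequality and \eqref{eq:close} complete the proof. \qed

\begin{thebibliography}{99}

\bibitem{Ak} T.~Akhunov, \emph{Local well-posedness of quasi-linear systems generalizing KdV}, Commun. Pure Appl. Anal. \textbf{12} (2013).

\bibitem{AAW} T.~Akhunov, D.~M. Ambrose, and J.~D. Wright, \emph{Well-posedness of fully nonlinear KdV-type evolution equations}, Nonlinearity \textbf{32} (2019).

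\bibitem{Ch02} H.~Chihara, \emph{Smoothing effects of dispersive pseudodifferential equations}, Comm. Partial Differential Equations \textbf{27} (2002).

\bibitem{Ch13} H.~Chihara, \emph{Schr\"odinger flow into almost Hermitian manifolds}, Bull. Lond. Math. Soc. \textbf{45} (2013).

\bibitem{CO} H.~Chihara and E.~Onodera, \emph{A fourth-order dispersive flow into K\"ahler manifolds}, Z. Anal. Anwend. \textbf{34} (2015).

\bibitem{CLS} F.~H. Clarke, Yu.~S. Ledyaev, and R.~J. Stern, \emph{Asymptotic stability and smooth Lyapunov functions}, J. Differential Equations \textbf{149} (1998).

\bibitem{CKS} W.~Craig, T.~Kappeler, and W.~Strauss, \emph{Gain of regularity for equations of KdV type}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{9} (1992).

\bibitem{DW} Q.~Ding and Y.~Wang, \emph{Vortex filament on symmetric Lie algebras and generalized bi-Schr\"odinger flows}, Math. Z. \textbf{290} (2018).

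\bibitem{Doi} S.~Doi, \emph{Remarks on the Cauchy problem for Schr\"odinger-type equations}, Comm. Partial Differential Equations \textbf{21} (1996).

\bibitem{HG} B.~Harrop-Griffiths, \emph{Large data local well-posedness for a class of KdV-type equations}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{Iv} V.~Ivrii, \emph{Microlocal analysis and precise spectral asymptotics}, Springer, 1998.

\bibitem{Je} T.~Jecko, \emph{Non-trapping condition for semiclassical Schr\"odinger operators with matrix-valued potentials}, Math. Phys. Electron. J. \textbf{11} (2005).

\bibitem{JO} I.-J. Jeong and S.-J. Oh, \emph{Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field}, arXiv preprint, February 2024.

\bibitem{Ka} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal. \textbf{58} (1975).

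\bibitem{KPRV} C.~E. Kenig, G.~Ponce, C.~Rolvung, and L.~Vega, \emph{The general quasilinear ultrahyperbolic Schr\"odinger equation}, Adv. Math. \textbf{206} (2006).

\bibitem{KPV94} C.~E. Kenig, G.~Ponce, and L.~Vega, \emph{Higher-order nonlinear dispersive equations}, Proc. Amer. Math. Soc. \textbf{122} (1994).

\bibitem{KPV98} C.~E. Kenig, G.~Ponce, and L.~Vega, \emph{Smoothing effects and local existence theory for the generalized nonlinear Schr\"odinger equations}, Invent. Math. \textbf{134} (1998).

\bibitem{KPV04} C.~E. Kenig, G.~Ponce, and L.~Vega, \emph{The Cauchy problem for quasi-linear Schr\"odinger equations}, Invent. Math. \textbf{158} (2004).

\bibitem{KS} C.~E. Kenig and G.~Staffilani, \emph{Local well-posedness for higher order nonlinear dispersive systems}, J. Fourier Anal. Appl. \textbf{3} (1997).

\bibitem{Le} J.~L. Levandosky, \emph{Smoothing properties of nonlinear dispersive equations in two spatial dimensions}, J. Differential Equations \textbf{175} (2001).

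\bibitem{MMT} J.~L. Marzuola, J.~Metcalfe, and D.~Tataru, \emph{Quasilinear Schr\"odinger equations III: Large data and short time}, Arch. Ration. Mech. Anal. \textbf{242} (2021).

\bibitem{Miz} S.~Mizohata, \emph{On the Cauchy problem}, Academic Press, 1985.

\bibitem{On} E.~Onodera, \emph{Local well-posedness for fourth-order nonlinear dispersive systems on the one-dimensional torus under structural conditions}, arXiv:2607.06301.

\bibitem{PT} B.~Pineau and M.~A. Taylor, \emph{Low regularity solutions for the general quasilinear ultrahyperbolic Schr\"odinger equation}, arXiv:2310.19221.

\end{thebibliography}
\end{document}
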